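\documentclass{amsart}

\usepackage{amsmath,amsfonts,amscd,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sha}{Sha}

\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\m{{\mathfrak m}}
\def\ab{{\rm ab}}
\def\eps{\varepsilon}

\begin{document}

\title[Heegaard splittings of pro-$p$ groups]{Heegaard splittings of pro-$p$ Poincar\'e groups and of Galois groups of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

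\begin{abstract}
We prove the pro-$p$ form of Wall's conjecture on Poincar\'e duality groups of dimension 3: every pro-$p$ Poincar\'e group of dimension 3 is obtained by gluing two free groups along a Demushkin group. The splitting exists in every genus from the rank of the group upwards, and in each genus it is unique. In particular, these groups are exactly the one-ended pro-$p$ groups with a presentation whose relators satisfy one explicit identity. There is no restriction on the prime or on the orientation character.

As an application of the method, we construct a Heegaard splitting of the Galois group of the maximal $p$-extension, unramified outside a finite set $S\supseteq\{v\mid p\infty\}$, of any number field containing the $p$-th roots of unity. This refines the reciprocity law to an exact identity among the local relations in a free pro-$p$ group.
\end{abstract}

\maketitle

\tableofcontents

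\section{Introduction}

Wall's problem \cite{Wall} asks whether every Poincar\'e duality group of dimension~3 is the fundamental group of a closed 3-manifold. In the orientable case the question can be put without mentioning manifolds. By work of Stallings and Jaco \cite{Sta,Jac}, the fundamental groups of closed orientable 3-manifolds are precisely the pushouts of two surjections from a surface group of genus $g$ onto free groups of rank $g$. So the problem is whether duality forces a group to have such a \emph{Heegaard splitting}.

In this form the problem makes equally good sense for pro-$p$ groups, with Demushkin groups in place of surface groups, and this is the version that we solve. (We prove nothing about the discrete one.) The pro-$p$ setting is also the one that occurs in number theory. Rings of $S$-integers resemble 3-manifolds whose boundary components are the local fields at $S$, see \cite{Mor}, and it is natural to ask whether they too can be cut along a ``surface''. We show that their pro-$p$ Galois groups can, in an essentially unique way.

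\subsection{Poincar\'e groups of dimension 3}\label{ss:intropd}

Recall that a pro-$p$ group $G$ is a \emph{Poincar\'e group of dimension $n$} if it has cohomological dimension $n$, the groups $H^i(G,\F_p)$ are finite, $H^i(G,\F_p[[G]])=0$ for $i<n$, and its dualising module is isomorphic to $\Q_p/\Z_p$ as a group; see \cite{NSW} (3.4.6) and \S3.7, or \cite{SerGC} I.4.5. The character $\chi:G\to\Z_p^\times$ by which $G$ acts on the dualising module is its \emph{orientation}.

The Poincar\'e groups of dimension 2 are the (infinite) Demushkin groups. They were classified by Demushkin, Serre and Labute \cite{Dem,SerD,Lab}, well before the corresponding discrete groups were shown to be surface groups \cite{EL}. Wilkes \cite{Wil} has extended the classification to pairs.

In dimension 3 there are uncountably many groups, already among the semidirect products $\Z_p^2\rtimes\Z_p$, so they cannot all be completions of 3-manifold groups. Previous work has dealt with the $p$-adic analytic ones \cite{GK}, with those that arise as completions \cite{KZ}, and with their subgroups \cite{CZ}. The closest results to ours are those of Turaev \cite{Tur} and of Sawin--Wood \cite{SW}. They describe the nilpotent quotients and the profinite limits of 3-manifold groups in terms of duality, so they concern approximation by manifolds, one quotient at a time. To our knowledge no exact description of the general pro-$p$ Poincar\'e group of dimension 3 has been given.

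Let us say that a finitely generated pro-$p$ group $G$ has \emph{one end} if it is infinite and $H^1(G,\F_p[[G]])=0$.

\begin{theorem}\label{thm:intropres}
Let $G$ be a finitely generated pro-$p$ group and $\chi:G\to\Z_p^\times$ a character. Then $G$ is a Poincar\'e group of dimension 3 with orientation $\chi$ if and only if it has one end and admits a presentation
$$
 G=\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle
$$
such that, in the free pro-$p$ group on $x_1,\dots,x_g$,
\begin{equation}\label{eq:identity}\tag{$*$}
 \bigl(x_1r_1x_1^{-1}r_1^{-\chi(x_1)}\bigr)\cdots\bigl(x_gr_gx_g^{-1}r_g^{-\chi(x_g)}\bigr)=1 .
\end{equation}
In this case every minimal system of generators of $G$ is part of such a presentation.
\end{theorem}

The presentation is constructed in Theorem \ref{thm:existence}, and the converse follows from Lemma \ref{lem:prestosplit} and Theorem \ref{thm:converse}. For $\chi=1$ the result should be compared with Gonz\'alez-Acu\~na's characterisation of 3-manifold groups by Artin presentations~\cite{GA}.

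\begin{example}
Take $\chi=1$ and write $[a,b]=aba^{-1}b^{-1}$. In the free pro-$p$ group on $x,y,z$ the elements $xyx^{-1}$, $zxz^{-1}$, $yzy^{-1}$ form a basis, and the Hall--Witt identity reads
$$
 [xyx^{-1},[z,x]]\cdot[zxz^{-1},[y,z]]\cdot[yzy^{-1},[x,y]]=1 .
$$
This is \eqref{eq:identity} for $G=\Z_p^3$. The presentations $\langle x\mid x^{p^n}\rangle$ and $\langle x\mid 1\rangle$ also satisfy \eqref{eq:identity}. They correspond to a lens space and to $S^1\times S^2$, and show that the condition on ends is needed.
\end{example}

\subsection{Heegaard splittings}\label{ss:introheeg}

\begin{definition}\label{def:heegaard}
A \emph{Heegaard splitting of genus $g\ge1$} of a pro-$p$ group $G$ consists of a Demushkin group $\Pi$ of rank $2g$, two closed normal subgroups $A,B$ of $\Pi$, and an isomorphism $\Pi/AB\cong G$. We require that $\Pi/A$ and $\Pi/B$ be free of rank $g$ and that the orientation of $\Pi$ be trivial on $AB$. The resulting character of $G$ is the \emph{orientation} of the splitting.

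Two splittings are \emph{equivalent} if there is an isomorphism $\Pi\to\Pi'$ that carries $A$ to $A'$ and $B$ to $B'$, and induces the identity on $G$.
\end{definition}

\begin{theorem}\label{thm:introheeg}
Let $G$ be a pro-$p$ group of finite rank $d$.

(i) $G$ is a Poincar\'e group of dimension 3 if and only if it has one end and admits a Heegaard splitting. Its orientation is then that of the splitting.

(ii) In this case $G$ has a Heegaard splitting of genus $g$ for every $g\ge d$.

(iii) Any two of its Heegaard splittings of the same genus are equivalent.
\end{theorem}

Parts (i) and (ii) follow from Corollary \ref{cor:allgenera} and Theorem \ref{thm:converse}, and (iii) is Theorem \ref{thm:unique}. Both (ii) and (iii) are false for 3-manifolds: the Heegaard genus can exceed the rank of the fundamental group \cite{BZ}, and splittings of minimal genus need not be unique \cite{BGM}.

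\subsection{Number fields}\label{ss:intronf}

Let $K$ be a number field containing $\mu_p$; for $p=2$ this is no condition. Let $S$ be a finite set of non-complex places that contains the real places and those above $p$. Write $G_S$ for the Galois group of the maximal $p$-extension of $K$ unramified outside $S$, and $\chi$ for its cyclotomic character. The rank of $G_S$ is
$$
 d=r_2+|S|+s,\qquad s=\dim_{\F_p}\Cl_S/p\Cl_S ,
$$
where $r_2$ is the number of complex places and $\Cl_S$ is the $S$-class group.

For $v\in S$ the Galois group $G_v$ of the maximal $p$-extension of $K_v$ has a minimal presentation $L_v/(w_v)$ with a single relator. We normalise $w_v$ so that it represents the local invariant map (see \S\ref{ss:cft}). It is classical that $G_S$ is defined by the local relations together with $s$ further ones, and that one local relation can be omitted; see \cite{Koch} Ch.~11. The theorem below gives the exact dependence between these relations.

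\begin{theorem}\label{thm:intronf}
Let $F\to G_S$ be a surjection from a free pro-$p$ group of rank $d$, with kernel $N$. Order the set $S$.

(i) The maps $G_v\to G_S$ lift to homomorphisms $\iota_v:L_v\to F$, and there are $x_1,\dots,x_s\in F$ and $\rho_1,\dots,\rho_s\in N$, such that the $\iota_v(w_v)$ and the $\rho_i$ generate $N$ as a normal subgroup, and
$$
 \prod_{v\in S}\iota_v(w_v)\cdot\prod_{i=1}^s x_i\rho_ix_i^{-1}\rho_i^{-\chi(x_i)}=1\qquad\text{in }F .
$$

(ii) Let $C$ be the free pro-$p$ product of the $G_v$ for $v\in S$ and of a free group of rank $s$. There is a pushout square of surjections
$$
\begin{CD}
 \Pi @>>> C\\
 @VVV @VVV\\
 F @>>> G_S
\end{CD}
$$
in which $C\to G_S$ extends the maps $G_v\to G_S$, and $\Pi$ is a Demushkin group of rank $2d$ with orientation $\chi$, whose fundamental class maps to the sum of those of the $G_v$.

(iii) For a given map $C\to G_S$, such a square is unique up to an isomorphism of $\Pi$ and an automorphism of $F$ over $G_S$.
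\end{theorem}

Parts (i) and (ii) are proved in \S\ref{ss:nfexist} and part (iii) in \S\ref{ss:nfunique}. In topological language, (ii) decomposes a 3-manifold with boundary into a handlebody and a compression body. The analogous cutting and pasting for local fields, one dimension lower, is studied in \cite{Gro,GB}.

\begin{example}
Take $K=\Q$, $p=2$ and $S=\{\infty,2,\ell_1,\dots,\ell_n\}$, so that $s=0$ and $d=n+2$. The theorem says that complex conjugation, the generators of $G_2$, and suitably normalised Frobenius elements and generators of inertia at the $\ell_i$ have lifts to $F$ with
$$
 c^2\cdot\iota_2(w_2)\cdot\prod_{i=1}^n\sigma_i\tau_i\sigma_i^{-1}\tau_i^{-\ell_i}=1 .
$$
Modulo the third term of the Zassenhaus filtration, this is the product formula for the quadratic Hilbert symbol on $S$-units.
\end{example}

\begin{remark}
All three theorems rest on one statement in the style of Hensel's lemma, Proposition \ref{prop:hensel}, which determines the values that a Demushkin relator takes as its variables move in prescribed cosets. It is proved by successive approximation, as in the classification of Demushkin groups \cite{SerD,Lab}, but along a filtration attached to an arbitrary normal subgroup. Its Corollary \ref{cor:cover} is a counterpart of the stable classification of finite quotients of surface groups by their classes in $H_2$, see \cite{DT}; here no stabilisation is needed.
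\end{remark}

\subsection{Notation}

All groups are pro-$p$ groups, homomorphisms are continuous, and subgroups are closed. Generation is meant topologically, and the \emph{rank} is the least number of generators. A character $\chi:E\to\Z_p^\times$ automatically satisfies $\chi\equiv1\bmod p$. We use the same letter for its pullbacks and for its extension to $\Z_p[[E]]$.

\smallskip
\begin{tabular}{ll}
$\Phi(E)$ & the Frattini subgroup $E^p[E,E]$\\
$\{f,m\}$ & the twisted commutator $fmf^{-1}m^{-\chi(f)}$, for $m\in\ker\chi$\\
$\{E,N\}$ & the subgroup generated by all $\{f,m\}$ with $f\in E$, $m\in N$\\
$I_\chi$ & $\Q_p/\Z_p$, with $f$ acting on the left as $\chi(f)$\\
$\Z_\chi$ & $\Z_p$, with $f$ acting on the right as $\chi(f)$\\
$H_i(E,\chi)$ & homology with coefficients in $\Z_\chi$, the dual of $H^i(E,I_\chi)$\\
$\eps$ & the augmentation $\Z_p[[E]]\to\Z_p$\\
$\partial_j$ & the Fox derivatives for a basis $y_j$, so $f-1=\sum_j(\partial_jf)(y_j-1)$\\
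$X^*$ & the Pontryagin dual of $X$
\end{tabular}

\section{Values of Demushkin words}\label{s:words}

This section contains the group theory on which the rest of the paper depends. We recall the basic facts in \S\ref{ss:words}, prove the approximation result in \S\ref{ss:hensel}, and deduce a uniqueness criterion for splittings in \S\ref{ss:fibre}.

\subsection{Demushkin words}\label{ss:words}

Let $F$ be free on $y_1,\dots,y_n$, let $Q=F/N$ and $\Lambda=\Z_p[[Q]]$. There is an exact sequence of left $\Lambda$-modules (\cite{NSW} \S5.6)
\begin{equation}\label{eq:lyndon}
 0\longrightarrow N^\ab\xrightarrow{\ (\partial_j)\ }\Lambda^n\xrightarrow{\ (y_j-1)\ }\Lambda\longrightarrow\Z_p\longrightarrow0 .
\end{equation}
If $\chi$ is a character of $Q$, then $\{F,N\}$ is normal in $F$ and contains $[N,N]$, and $N/\{F,N\}=\Z_\chi\hat\otimes_\Lambda N^\ab$. So \eqref{eq:lyndon} gives a twisted Hopf formula, functorial in $(F,N)$:
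\begin{equation}\label{eq:hopf}
 H_2(Q,\chi)=\bigl\{r\in N/\{F,N\}\ \big|\ \chi(\partial_jr)=0\text{ for all }j\bigr\}.
\end{equation}

\begin{definition}
Let $L$ be free on $y_1,\dots,y_n$ and let $\chi$ be a character of $L$. An element $w\in\Phi(L)$ is a \emph{Demushkin word with orientation $\chi$} if
\begin{itemize}
\item[(a)] the matrix $\bigl(\eps(\partial_i\partial_jw)\bigr)_{i,j}$ is invertible mod $p$, and
\item[(b)] $\chi(\partial_jw)=0$ for all $j$.
\end{itemize}
\end{definition}

The matrix in (a) is, up to sign, that of the cup product on $H^1(L/(w),\F_p)$, and (b) is Labute's characterisation of the orientation (\cite{Lab} Prop.~3 and Thm.~4). Thus for $n\ge2$ the group $\Pi=L/(w)$ is a Demushkin group with orientation $\chi$, and every Demushkin group arises in this way. For $n=1$ we only get the group of order 2.

By \eqref{eq:hopf}, $w$ gives a generator of $H_2(\Pi,\chi)$; for $n\ge2$ this group is isomorphic to $\Z_p$. We call any generator a \emph{fundamental class} and denote it by $[\Pi]$. Each one is represented by a Demushkin word, namely $w^u$ for some $u\in\Z_p^\times$.

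\begin{example}\label{ex:words}
The word $\{a,b\}$ in the free group on $a,b$ is a Demushkin word for every $\chi$ with $\chi(b)=1$. Indeed, (b) is immediate, and the matrix in (a) has the shape $\left(\begin{smallmatrix}0&\pm1\\ \mp1&*\end{smallmatrix}\right)$. A product of Demushkin words in disjoint sets of variables is again one, since its matrix mod $p$ is block diagonal. In particular $\prod_{i=1}^g\{a_i,b_i\}$ is a Demushkin word whenever all $\chi(b_i)=1$.
\end{example}

\subsection{Successive approximation}\label{ss:hensel}

\begin{notation}\label{not:filt}
Let $E$ be a finitely generated group with a character $\chi$, and let $N$ be a normal subgroup contained in $\Phi(E)\cap\ker\chi$. Put
$$
 N_1=N,\qquad N_{k+1}=N_k^p[E,N_k],\qquad T_k=\{E,N_k\}.
$$
These subgroups are normal in $E$, and $\bigcap N_k=1$. As $\chi\equiv1\bmod p$, we have $T_k\subseteq N_{k+1}$.
\end{notation}

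\begin{lemma}\label{lem:bilinear}
For every $k\ge1$,
\begin{itemize}
\item[(a)] $[N,N_k]\subseteq T_{k+1}$; in particular $N_k/T_{k+1}$ is abelian;
\item[(b)] the map $E\times N_k\to T_k/T_{k+1}$ given by $\langle f,m\rangle=\{f,m\}T_{k+1}$ is a homomorphism in each variable, and its values are killed by $p$;
\item[(c)] if $e_1,\dots,e_n$ generate $E$, then every element of $T_k/T_{k+1}$ has the form $\sum_i\langle e_i,m_i\rangle$ with $m_i\in N_k$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in $E/T_{k+1}$, where each $f$ acts on $N_{k+1}$ by raising to the power $\chi(f)$. In particular $N$ centralises $N_{k+1}$.

Fix $m\in N_k$ and put $c(f)=\{f,m\}\in N_{k+1}$, so that
$$
 fmf^{-1}=c(f)\,m^{\chi(f)} .
$$
The two factors on the right commute. Taking $p$-th powers gives $c(f)^p=\{f,m^p\}$, which is trivial because $m^p\in N_{k+1}$. As $\chi\equiv1\bmod p$, it follows that $c(f)$ is central. Conjugating $m$ by $f'$ and then by $f$ now gives
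$$
 c(ff')=c(f')\,c(f)^{\chi(f')}=c(f)\,c(f').
$$
So $c$ is a homomorphism to an elementary abelian group, and it vanishes on $\Phi(E)\supseteq N$. For $f\in N$ we have $c(f)=[f,m]$, which proves (a).

Since $N_k/T_{k+1}$ is abelian, $\{f,m\}$ is also multiplicative in $m$, which proves (b). By (b), the sums in (c) form a closed subgroup containing all the $\langle f,m\rangle$, and (c) follows.
\end{proof}

\begin{proposition}\label{prop:hensel}
With $E$, $\chi$ and $N$ as in Notation \ref{not:filt}, let $\phi:L\to E$ be a surjection from a free group, and let $w\in L$ be a Demushkin word with orientation $\chi\circ\phi$. Then for every $k\ge1$ and every $t\in T_k\,\phi(w)$ there is a surjection $\psi:L\to E$ with
$$
 \psi\equiv\phi\bmod N_k\qquad\text{and}\qquad\psi(w)=t .
$$
\end{proposition}

\begin{proof}
A homomorphism that is congruent to $\phi$ mod $N$ is again surjective, as $N\subseteq\Phi(E)$, and it pulls $\chi$ back to the same character. It therefore suffices to find $\phi'\equiv\phi\bmod N_k$ with $t\in T_{k+1}\phi'(w)$. Repeating this step for $k+1,k+2,\dots$ then gives a convergent sequence of homomorphisms, whose limit is the required $\psi$.

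Write the abelian group $V=N_k/T_{k+1}$ additively, and let $L$ act on it by conjugation through $\phi$. An element $l\in L$ acts by $l\cdot m=\chi(l)m+\langle\phi(l),m\rangle$, and $l\equiv\prod_iy_i^{\eps(\partial_il)}\bmod\Phi(L)$. By Lemma \ref{lem:bilinear}(b), linearity and continuity,
$$
 \lambda\cdot m=\chi(\lambda)m+\sum_i\eps(\partial_i\lambda)\,\langle\phi(y_i),m\rangle
 \qquad\text{for all }\lambda\in\Z_p[[L]].
$$

Given $m_1,\dots,m_n\in N_k$, define $\phi'$ by $\phi'(y_j)=m_j\phi(y_j)$. Then $l\mapsto\phi'(l)\phi(l)^{-1}$ is a crossed homomorphism $L\to V$, so its value at $w$ is $\sum_j(\partial_jw)\cdot m_j$. Since $\chi(\partial_jw)=0$, this equals
$$
 \sum_i\Bigl\langle\phi(y_i),\ \sum_j\eps(\partial_i\partial_jw)\,m_j\Bigr\rangle .
$$
The matrix $\bigl(\eps(\partial_i\partial_jw)\bigr)$ is invertible and the $\phi(y_i)$ generate $E$. By Lemma \ref{lem:bilinear}(c), the sum takes every value in $T_k/T_{k+1}$ as the $m_j$ vary. We choose them so that it is the class of $t\phi(w)^{-1}$.
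\end{proof}

\begin{corollary}\label{cor:cover}
Let $P$ be a group of finite rank $n$ with a character $\chi$. Let $\phi:\Pi\to P$ and $\phi':\Pi'\to P$ be surjections from Demushkin groups of rank $n$ with orientation $\chi$. If $\phi_*[\Pi]=\phi'_*[\Pi']$ in $H_2(P,\chi)$, then there is an isomorphism $\psi:\Pi\to\Pi'$ with $\phi'\psi=\phi$.
\end{corollary}

\begin{proof}
Write $\Pi=L/(w)$ and $\Pi'=L'/(w')$, where $w$ and $w'$ are Demushkin words that represent the given fundamental classes. The kernel $N$ of $L'\to P$ lies in $\Phi(L')$, since the two groups have the same rank. So $\phi$ lifts to a surjection $\tilde\phi:L\to L'$. By \eqref{eq:hopf}, the hypothesis says that $w'\in\{L',N\}\,\tilde\phi(w)$.

Proposition \ref{prop:hensel} with $k=1$ provides another surjective lift that sends $w$ to $w'$. A surjection between free groups of the same finite rank is an isomorphism, so this lift induces the required $\psi$.
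\end{proof}

\subsection{Fibre products}\label{ss:fibre}

\begin{notation}\label{not:fibre}
Let $G$ be a group with a character $\chi$. Put $\Lambda=\Z_p[[G]]$ and let $\m$ be its maximal ideal. Suppose that we are given surjections $F\to G$ and $C\to G$, with kernels $N$ and $R$, such that
\begin{itemize}
\item $F$ is free on $x_1,\dots,x_g$,
\item $R$ is a free group, and $R/R^p[C,R]$ has dimension $g$.
\end{itemize}
Put $P=F\times_GC$. The extension $1\to R\to P\to F\to1$ splits, so $P$ has rank $2g$.

Let $M=H_1(R,\Z_\chi)$. This is $R^\ab$ with a right action of $G$ twisted by $\chi$, and $M/M\m=R/R^p[C,R]$. As $R$ and $F$ are free, the Hochschild--Serre spectral sequence gives
$$
 H_2(P,\chi)=H_1(F,M)=\Bigl\{(m_i)\in M^g\ \Big|\ \sum_im_i(x_i-1)=0\Bigr\}.
$$
We write $c\mapsto\bar c$ for the natural map from this group to $H_1(G,M)$.
\end{notation}

\begin{proposition}\label{prop:fibre}
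In the setting of Notation \ref{not:fibre}, let $\phi:\Pi\to P$ and $\phi':\Pi'\to P$ be surjections from Demushkin groups of rank $2g$ with orientation $\chi$. Put $c=\phi_*[\Pi]=(m_i)$ and $c'=\phi'_*[\Pi']=(m_i')$.
\begin{itemize}
\item[(a)] The $m_i$ reduce to a basis of $M/M\m$.
\item[(b)] If $\bar c=\bar c'$, then there are an automorphism $\alpha$ of $F$ over $G$ and an isomorphism $\psi:\Pi\to\Pi'$ with $\phi'\psi=(\alpha\times1)\phi$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Suppose that a linear form $\beta$ on $M/M\m$ kills all the $m_i$. View it as a $P$-invariant character of $R$, and extend it to $\tilde\beta\in H^1(P,\F_p)$ using the splitting. The spectral sequence is compatible with cup products, so for $\xi\in H^1(F,\F_p)$ the value of $\xi\cup\tilde\beta$ on $c$ is
$$
 \pm\sum_i\xi(x_i)\beta(m_i)=0 .
$$
Hence $\tilde\beta$ is orthogonal to $H^1(F,\F_p)$ inside $H^1(\Pi,\F_p)$. This subspace is isotropic, because $H^2(F,\F_p)=0$, and it has dimension $g$, so it is its own annihilator. Thus $\tilde\beta$ comes from $F$, and $\beta=0$. The $g$ elements $m_i$ therefore span the $g$-dimensional space $M/M\m$.

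(b) By \eqref{eq:lyndon}, the kernel of $H_1(F,M)\to H_1(G,M)$ is the image of the map
$$
 M\hat\otimes_\Lambda N^\ab\longrightarrow M^g,\qquad m\otimes n\longmapsto(m\,\partial_jn)_j .
$$
By (a) and Nakayama's lemma the $m_i$ generate $M$, so every element of the tensor product has the form $\sum_im_i\otimes n_i$. Hence there are $n_1,\dots,n_g\in N$ with
$$
 m'_j=m_j+\sum_im_i\,\partial_jn_i=\sum_im_i\,\partial_j(n_ix_i).
$$

Let $\alpha$ be the endomorphism of $F$ over $G$ given by $x_i\mapsto n_ix_i$. By (a) for $\phi$ and $\phi'$, the matrix $\bigl(\partial_j\alpha(x_i)\bigr)$ carries one basis of $M/M\m$ to another, so it is invertible mod~$\m$. Its reduction is the matrix of $\alpha$ on $F/\Phi(F)$, so $\alpha$ is an automorphism.

The automorphism $\alpha\times1$ of $P$ is the identity on $R$, and acts on $H_1(F,M)$ through this matrix of Fox derivatives. Thus $(\alpha\times1)_*c=c'$, and the claim follows from Corollary \ref{cor:cover}.
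\end{proof}

\section{Poincar\'e groups of dimension 3}\label{s:pd}

We now prove Theorems \ref{thm:intropres} and \ref{thm:introheeg}. The splittings are constructed in \S\ref{ss:exist}, the converse is in \S\ref{ss:converse}, and uniqueness is in \S\ref{ss:unique}.

\subsection{Existence of splittings}\label{ss:exist}

Duality gives the identity \eqref{eq:identity} in the relation module, and Proposition \ref{prop:hensel} then lifts it to the free group.

\begin{theorem}\label{thm:existence}
Let $G$ be a Poincar\'e group of dimension 3, of rank $d$ and with orientation $\chi$. Write $G=F/N$ with $F$ free on $x_1,\dots,x_d$. Then $N$ is generated as a normal subgroup by elements $r_1,\dots,r_d$ with $\prod_i\{x_i,r_i\}=1$.
\end{theorem}

\begin{proof}
Let $\Lambda=\Z_p[[G]]$, with maximal ideal $\m$. By duality, $H^i(G,\F_p)$ has dimension $1,d,d,1$ for $i=0,1,2,3$. Continuing \eqref{eq:lyndon} to a minimal free resolution of $\Z_p$, we see that $N^\ab$ is generated by $d$ elements $e_1,\dots,e_d$, subject to a single relation
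$$
 \sum_i\lambda_ie_i=0 .
$$
Moreover $H^3(G,X)=X/\sum_i\lambda_iX$ for every finite $\Lambda$-module $X$. So the dualising module $I_\chi$ is the dual of $\Lambda/\sum_i\lambda_i\Lambda$, and the right ideal $\sum_i\lambda_i\Lambda$ is the kernel $J$ of $\chi:\Lambda\to\Z_p$.

The automorphism $f\mapsto\chi(f)^{-1}f$ of $\Lambda$ carries the augmentation ideal to $J$. Hence $J/J\m$ has dimension $d$, and the elements $x_j-\chi(x_j)$ are a minimal system of generators of $J$ as a right ideal. It follows that $\lambda_i=\sum_j(x_j-\chi(x_j))u_{ji}$ for an invertible matrix $(u_{ji})$. Replacing $e_j$ by $\sum_iu_{ji}e_i$, we may assume that
$$
 \sum_j(x_j-\chi(x_j))\,e_j=0 .
$$
Choose lifts $r_j^0\in N$ of the $e_j$. Then $\prod_j\{x_j,r^0_j\}\in[N,N]$.

Since $N\subseteq\Phi(F)$, we can use Notation \ref{not:filt} with $E=F$. Let $L$ be free on $a_1,b_1,\dots,a_d,b_d$, let $\phi:L\to F$ be given by $a_j\mapsto x_j$ and $b_j\mapsto r_j^0$, and put $w=\prod_j\{a_j,b_j\}$. By Lemma \ref{lem:bilinear}(a),
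$$
 \phi(w)\in[N,N]\subseteq T_2 .
$$
Proposition \ref{prop:hensel} gives $\psi\equiv\phi\bmod N_2$ with $\psi(w)=1$. The $\psi(b_j)$ generate $N/N_2$, so they generate $N$ as a normal subgroup.

Finally, $x_j\mapsto\psi(a_j)$ defines an automorphism $\alpha$ of $F$ over $G$. The elements $r_j=\alpha^{-1}\psi(b_j)$ have the required properties.
\end{proof}

\begin{lemma}\label{lem:prestosplit}
Let $G=\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$, with $g\ge1$, and let $\chi$ be a character of $G$ such that \eqref{eq:identity} holds. Then $G$ has a Heegaard splitting of genus $g$ with orientation~$\chi$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the Demushkin group with relator $\prod_i\{a_i,b_i\}$, where $\chi(a_i)=\chi(x_i)$ and $\chi(b_i)=1$. It has two surjections onto the free group on the $x_i$. Both send $a_i$ to $x_i$; the first sends $b_i$ to $1$ and the second sends $b_i$ to $r_i$. Let $A$ and $B$ be their kernels. As $A$ is the normal closure of the $b_i$, we have $\Pi/AB=G$.
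\end{proof}

\begin{corollary}\label{cor:allgenera}
A Poincar\'e group of dimension 3 and rank $d$ has a Heegaard splitting of every genus $g\ge d$.
\end{corollary}

\begin{proof}
To the presentation in Theorem \ref{thm:existence} add generators $x_i$ and relators $r_i=x_i$ for $d<i\le g$. This preserves \eqref{eq:identity}, so Lemma \ref{lem:prestosplit} applies.
\end{proof}

\subsection{Duality from a splitting}\label{ss:converse}

\begin{theorem}\label{thm:converse}
Suppose that $G$ has one end and admits a Heegaard splitting with orientation $\chi$. Then $G$ is a Poincar\'e group of dimension 3 with orientation $\chi$.
\end{theorem}

\begin{proof}
Let $(\Pi,A,B)$ be the splitting and $g$ its genus. For a discrete $p$-primary $G$-module $X$, let $h^i(X)$ be the cohomology of the cone, shifted by $-1$, of the difference of the inflation maps on cochains
$$
 C^\bullet(\Pi/A,X)\oplus C^\bullet(\Pi/B,X)\longrightarrow C^\bullet(\Pi,X).
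$$
The $h^i$ form a $\delta$-functor that commutes with direct limits. Since $\Pi/A$ and $\Pi/B$ are free, the long exact sequence of the cone gives $h^i=0$ for $i>3$, and
\begin{align*}
 h^0(X)&=X^G,\\
 h^1(X)&=H^1(\Pi/A,X)\cap H^1(\Pi/B,X)=H^1(G,X),\\
 h^2(X)&=H^1(\Pi,X)\big/\bigl(H^1(\Pi/A,X)+H^1(\Pi/B,X)\bigr),\\
 h^3(X)&=H^2(\Pi,X).
\end{align*}

Suppose that $X$ is finite and killed by $p$. The subspaces $H^1(\Pi/A,X)$ and $H^1(\Pi/A,X^*)$ are orthogonal under Poincar\'e duality for $\Pi$, because $H^2(\Pi/A,\F_p)=0$. The Euler characteristics of $\Pi/A$ and $\Pi$ are $1-g$ and $2-2g$, so the sum of the dimensions of these two subspaces is
$$
 (2g-2)\dim X+\dim X^G+\dim(X^*)^G=\dim H^1(\Pi,X).
$$
They are therefore exact annihilators, and the same holds for $B$. It follows that, naturally in $X$,
\begin{equation}\label{eq:hdual}
 h^2(X)=H^1(G,X^*)^*\qquad\text{and}\qquad h^3(X)=H^0(G,X^*)^* .
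\end{equation}

Let $W=\Map(G,\F_p)$ be the module of continuous functions; its dual is $\F_p[[G]]$. We have $h^1(W)=H^1(G,W)=0$. Passing to the limit in \eqref{eq:hdual} shows that $h^2(W)$ and $h^3(W)$ are dual to $H^1(G,\F_p[[G]])$ and $H^0(G,\F_p[[G]])$. Both vanish, as $G$ has one end. By d\'evissage and direct limits, $h^i(\Map(G,Y))=0$ for $i>0$ and all $p$-primary abelian groups $Y$. So the $\delta$-functor is effaceable, and
$$
 h^i(X)=H^i(G,X)\qquad\text{for all }i\text{ and }X .
$$

In particular, $G$ has cohomological dimension 3 and finite mod $p$ cohomology. For finite $X$ the group $H^3(G,X)=H^2(\Pi,X)$ is dual to $\Hom_G(X,I_\chi)$, so the dualising module is $I_\chi$. Lastly, by \eqref{eq:hdual} the group $H^2(G,\F_p[[G]])$ is dual to $H^1(G,W)=0$, and the groups in degrees 0 and 1 vanish by assumption.
\end{proof}

\subsection{Uniqueness of splittings}\label{ss:unique}

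\begin{theorem}\label{thm:unique}
Any two Heegaard splittings of the same genus of a Poincar\'e group of dimension 3 are equivalent.
\end{theorem}

\begin{proof}
Let $G$ be the group, $d$ its rank and $\chi$ its orientation. Let $(\Pi,A,B)$ be a splitting of genus $g$. By Theorem \ref{thm:converse}, its orientation is $\chi$.

Fix a surjection $F\to G$ with $F$ free of rank $g$, and let $N$ be the kernel. Then $N$ is free, and by the five-term exact sequence
$$
 \dim N/N^p[F,N]=g-d+\dim H^2(G,\F_p)=g .
$$
So we are in the setting of Notation \ref{not:fibre}, with $C=F$.

By Gasch\"utz's lemma, any two surjections onto $G$ from free groups of rank $g$ differ by an isomorphism. We can thus identify both $\Pi/A$ and $\Pi/B$ with $F$, over $G$. This gives a surjection
$$
 \phi:\Pi\longrightarrow\Pi/(A\cap B)=F\times_GF=P .
$$
Put $c=\phi_*[\Pi]=(m_i)$. Dimension shifting along \eqref{eq:lyndon} shows that
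$$
 H_1(G,M)\cong H_3(G,\chi)\cong\Z_p .
$$
The image of $\bar c$ in $H_1(G,M/M\m)=M/M\m\otimes G/\Phi(G)$ is $\sum_im_i\otimes x_i$, which is non-zero by Proposition \ref{prop:fibre}(a). So $\bar c$ is not divisible by $p$, and it generates $H_1(G,M)$.

The same applies to a second splitting $(\Pi',A',B')$ of genus $g$. After multiplying $[\Pi']$ by a unit we have $\bar c=\bar c'$. The isomorphism $\psi$ from Proposition \ref{prop:fibre}(b) is then an equivalence, since $\alpha\times1$ preserves the kernels of both projections and induces the identity on $G$.
\end{proof}

\begin{corollary}
Let $(\Pi,A,B)$ be a Heegaard splitting of a Poincar\'e group $G$ of dimension 3. Every automorphism of $G$ is induced by an automorphism of $\Pi$ that preserves $A$ and $B$, and also by one that interchanges them.
\end{corollary}

\begin{proof}
Compose the isomorphism $\Pi/AB\cong G$ with the given automorphism, swapping $A$ and $B$ in the second case, and apply Theorem \ref{thm:unique}.
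\end{proof}

\section{Galois groups with restricted ramification}\label{s:nf}

Finally, we prove Theorem \ref{thm:intronf}. We keep the notation of \S\ref{ss:intronf}, write $G=G_S$, and fix an isomorphism $\mu_{p^\infty}\cong I_\chi$.

\subsection{Input from class field theory}\label{ss:cft}

For $p$-primary modules, the cohomology of $G$ agrees with that of the full Galois group unramified outside $S$, and the cohomology of $G_v$ agrees with that of the absolute Galois group of $K_v$ (\cite{NSW} \S10.4 and \S7.5). Write $\Sha^i(X)$ for the kernel of $H^i(G,X)\to\prod_{v\in S}H^i(G_v,X)$. We will use the following standard facts.

\smallskip
(A) \emph{Local groups} (\cite{NSW} \S7.5, \cite{Lab}). Each $G_v$ is defined by a Demushkin word with orientation $\chi$. Its rank is $1$ for real $v$, $[K_v:\Q_p]+2$ for $v\mid p$, and $2$ otherwise. So these ranks add up to $2(d-s)$.

The invariant map $\inv_v:H^2(G_v,I_\chi)\to\Q_p/\Z_p$ is injective, and hence is a generator $[G_v]$ of $H_2(G_v,\chi)$. We choose the Demushkin word $w_v$ to represent it.

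\smallskip
(B) \emph{Reciprocity.} The sum $\sum_{v\in S}\inv_v$ vanishes on $H^2(G,I_\chi)$. Equivalently, the image of $\sum_v[G_v]$ in $H_2(G,\chi)$ is zero.

\smallskip
(C) \emph{Poitou--Tate duality} (\cite{Tate} \S3, \cite{Mil} I.4). The group $\Sha^3(X)$ vanishes for all $X$. The group $\Sha^1(\mu_p)=\Hom(\Cl_S,\mu_p)$ has dimension $s$, and there is a perfect pairing
$$
 \Sha^2(\F_p)\times\Sha^1(\mu_p)\longrightarrow\tfrac1p\Z/\Z .
$$
As $\mu_p\subset K$, an element $\xi\in\Sha^1(\mu_p)$ is a homomorphism that vanishes on every $G_v$, and Tate's cochain formula for the pairing takes the following form, up to sign. Let $\beta$ be a 2-cocycle representing a class in $\Sha^2(\F_p)$, and write $\beta\cup\xi=\delta\eta$ for a 2-cochain $\eta$ on $G$. Each $\eta|_{G_v}$ is a cocycle, and
$$
 (\beta,\xi)=\sum_{v\in S}\inv_v(\eta|_{G_v}).
$$

\subsection{The identity among the relations}\label{ss:nfexist}

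\begin{proof}[Proof of Theorem \ref{thm:intronf}(i,ii)]
By (C), the images of the $G_v$ span a subspace of codimension $s$ in $G/\Phi(G)$. Choose $g_1,\dots,g_s\in G$ that generate $G$ together with these images.

Let $L$ be the free product of the $L_v$ and of the free group on $a_1,b_1,\dots,a_s,b_s$. By (A), it is free of rank $2d$. Map it onto $G$ by the given maps on the $L_v$ and by $a_i\mapsto g_i$, $b_i\mapsto1$, and lift this map to $\phi:L\to F$. The lift is surjective because $N\subseteq\Phi(F)$. By Example \ref{ex:words},
$$
 w=\prod_{v\in S}w_v\cdot\prod_{i=1}^s\{a_i,b_i\}
$$
is a Demushkin word with orientation $\chi$.

The class of $\phi(w)$ in $N/\{F,N\}$ is the image of $\sum_v[G_v]$ under \eqref{eq:hopf}, which is zero by (B). Proposition \ref{prop:hensel} with $k=1$ therefore gives a surjection $\psi\equiv\phi\bmod N$ with $\psi(w)=1$. Put
$$
 \iota_v=\psi|_{L_v},\qquad x_i=\psi(a_i),\qquad\rho_i=\psi(b_i).
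$$
These satisfy the identity in (i).

Let $N'\subseteq N$ be the normal subgroup generated by the $\iota_v(w_v)$ and the $\rho_i$, and put $G'=F/N'$. We must show that $G'=G$. The $\iota_v$ induce lifts $G_v\to G'$ of the maps $G_v\to G$. The identity shows that $\prod_v\iota_v(w_v)\in\{F,N'\}$, so by \eqref{eq:hopf} the reciprocity law (B) also holds for $G'$.

We claim that inflation $H^2(G,\F_p)\to H^2(G',\F_p)$ is injective. Suppose that a cocycle $\beta$ on $G$ becomes a coboundary $\delta\gamma$ on $G'$. Since the maps $G_v\to G$ factor through $G'$, its class lies in $\Sha^2(\F_p)$. Take any $\xi\in\Sha^1(\mu_p)$, and let $\eta$ be as in (C). Then
$$
 \eta-\gamma\cup\xi
$$
is a 2-cocycle on $G'$. Its restriction to $G_v$ is $\eta|_{G_v}$, because $\xi$ vanishes there. Reciprocity for $G'$ now gives $(\beta,\xi)=0$. As the pairing is perfect, the class of $\beta$ is zero, which proves the claim.

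We also have $H^1(G,\F_p)=H^1(G',\F_p)$, since $N\subseteq\Phi(F)$. The five-term exact sequence shows that $N/N'$ has no non-zero $G'$-invariant homomorphism to $\F_p$. Hence $N=N'$, which completes the proof of (i).

For (ii), put $\Pi=L/(w)$ and let $\Pi\to F$ be induced by $\psi$. The quotient of $\Pi$ by the normal closure of the $w_v$ and the $b_i$ is $C$. The image of this normal closure in $F$ is $N'=N$, so the square is a pushout. By \eqref{eq:hopf} for the presentation $L\to C$, the class of $w$ maps to $\sum_v[G_v]$ in $H_2(C,\chi)$.
\end{proof}

\begin{example}
Let $p$ be an odd regular prime, $K=\Q(\mu_p)$, and let $S$ consist of the prime $v$ above $p$. Then $s=0$ and the identity reads $\iota_v(w_v)=1$. So $N=1$, and we recover the classical fact that $G_S$ is free of rank $(p+1)/2$. In the language of Theorem \ref{thm:intronf}(ii), here $\Pi=C=G_v$ and $G_S$ is itself a handlebody.
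\end{example}

\subsection{Uniqueness of the splitting}\label{ss:nfunique}

\begin{proof}[Proof of Theorem \ref{thm:intronf}(iii)]
Let $R$ be the kernel of $C\to G$. We first check the conditions in Notation \ref{not:fibre}, with $g=d$. We use that $H^i(C,X)=\bigoplus_vH^i(G_v,X)$ for $i\ge2$ (\cite{NSW} \S4.1).

By Shapiro's lemma, $H^2(R,\F_p)=\bigoplus_vH^2(G_v,\Map(G,\F_p))$. For real $v$ the summand vanishes because $G_v$ injects into $G$. For finite $v$ it is dual to $H^0(G_v,\F_p[[G]])$, which vanishes because $\chi(G_v)$ is infinite. So $R$ is free.

The cokernel of $H_2(C,\F_p)\to H_2(G,\F_p)$ is dual to $\Sha^2(\F_p)$, so it has dimension $s$ by (C). The group $C$ has rank $2d-s$ by (A). The five-term exact sequence gives
$$
 \dim R/R^p[C,R]=s+(2d-s)-d=d ,
$$
as required.

A square as in (ii) gives a surjection $\phi:\Pi\to P=F\times_GC$; put $c=\phi_*[\Pi]$. Since $R$ is free, the Hochschild--Serre spectral sequence for $C\to G$ has only two rows, and yields an exact sequence
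$$
 H_3(C,\chi)\longrightarrow H_3(G,\chi)\longrightarrow H_1(G,M)\longrightarrow H_2(C,\chi).
$$
The first map is surjective, because $\Sha^3(I_\chi)=0$. So the last map is injective. By functoriality of the spectral sequence, it sends $\bar c$ to the image of $[\Pi]$ in $H_2(C,\chi)$, which is $\sum_v[G_v]$.

Thus $\bar c$ is the same for all such squares, and the result follows from Proposition~\ref{prop:fibre}(b).
\end{proof}

\end{document}
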